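\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{facts}[theorem]{Facts}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{emp}[theorem]{}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}

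\begin{document}

\begin{abstract}
Let $G$ be a finite group. We prove that $G$ is the Galois group of a cover of the
projective line, over some number field, which has good reduction at every prime, the
primes dividing the order of $G$ included. More generally, every finite split embedding
problem for smooth projective curves over the ring $\Zb$ of all algebraic integers has a
solution which is again smooth over $\Zb$. This is false for non-split problems.

When the solution is allowed to have singular fibers, we show that every finite embedding
problem can be solved, in all characteristics at once. We also obtain an analogue of
Shafarevich's freeness conjecture for arithmetic surfaces: the Galois group of the maximal
extension of $\Qb(x)$ which is unramified at all Gauss valuations is a free profinite group.

\vspace*{.5cm}
\noindent
\begin{tiny}KEYWORDS. \end{tiny} Arithmetic surface, Embedding problem, Formal patching,
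Free profinite group, Good reduction, Integral point, Inverse Galois problem.

\vspace*{.3cm}
\noindent
\begin{tiny}MATHEMATICS SUBJECT CLASSIFICATION: 12F12, 14G32, 14H25, 14H30, 14H37.\end{tiny}
\end{abstract}

\title[Galois covers with everywhere good reduction]
{Galois covers with everywhere good reduction and a freeness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $K\subset\Qb$ be a number field with ring of integers $\cO_K$, and let $G$ be a finite
group. We study Galois covers of curves over $\cO_K$ which are still Galois with the same
group after reduction modulo any prime. Three existence theorems are stated in A, B, and C
below. They rest on a single construction, which is outlined in \ref{sum}.

\begin{definition}\label{def.cover}
A \emph{smooth curve} over a scheme $S$ is a smooth projective $S$-scheme whose fibers are
geometrically connected of dimension $1$. A \emph{$G$-cover} is a finite locally free
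$S$-morphism $Z\to B$ of degree $|G|$ between smooth curves, together with an action of $G$
on $Z$ by $B$-automorphisms which is faithful on $Z_s$ for all $s\in S$.
\end{definition}

Each fiber of a $G$-cover is thus a Galois branched cover with group $G$, and a $G$-cover
over $\cO_K$ is a Galois cover with everywhere good reduction. To \emph{enlarge $K$} will
mean to replace $K$ by a finite extension, and every object by its base change.

\bigskip\noindent
{\bf A. The inverse Galois problem with everywhere good reduction.}
By Riemann's Existence Theorem, $\PP^1_{\Qb}$ has a $G$-cover for every $G$. Such a cover
has potentially good reduction at any prime which does not divide $|G|$ and modulo which the
branch points stay distinct (\cite{SGA1}, XIII). No such criterion holds at the primes dividing
$|G|$, where the reduction is often singular or inseparable. Our first theorem shows that
these primes impose no restriction on $G$.

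\medskip\noindent
{\bf Theorem \ref{inverse}.} {\em Let $G$ be a non-trivial finite group. Then there exist a
number field $K$ and a $G$-cover $Z\to\PP^1_{\cO_K}$. Moreover, $Z$ can be chosen so that $G$
is the full automorphism group of every geometric fiber of $Z\to\Spec\cO_K$.}
\medskip

Over one algebraically closed field at a time, it is known that every finite group is a
Galois group over the projective line (see Harbater \cite{Ha1} in positive characteristic),
and is the automorphism group of a curve (Greenberg \cite{Gre}, Madden--Valentini
\cite{MV}). Theorem \ref{inverse} does both in all characteristics with the reductions of a
single curve. Good reduction at \emph{one} given prime can be obtained by combining patching
with the lifting theorem for cyclic covers of Obus--Wewers \cite{OW} and Pop \cite{Po3}, but
the ramification type of the cover so obtained depends on the prime. We have not found
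Theorem \ref{inverse} in the literature. The closest earlier work that we know of is that of
Harbater \cite{Ha2} on Galois covers of the projective line over rings of integers, whose
fibers are not required to be smooth, and that of Moret-Bailly \cite{MB2} on integral points
of moduli stacks. For recent work on covers of arithmetic surfaces over $\ZZ$, see \cite{KP}
and \cite{SY}.

We have no control on the field $K$. It cannot be taken to be $\QQ$, unless $G$ is a
subgroup of $S_3$ (\ref{overZ}).

\bigskip\noindent
{\bf B. Split embedding problems.}
Pop \cite{Po2} proved that finite split embedding problems over the function field of a curve
can be solved when the field of constants is large. The same is true for smooth curves over
$\Zb$.

\medskip\noindent
{\bf Theorem \ref{split}.} {\em Let $G=A\rtimes H$ be a finite group, and let $Y\to B$ be an
$H$-cover over $\cO_K$. After enlarging $K$, there exist a $G$-cover $Z\to B$ and a
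$B$-morphism $Z\to Y$ which is an $A$-cover and is equivariant with respect to $G\to H$.}
\medskip

Example \ref{nonsplit} shows that the hypothesis that $G\to H$ is split cannot be omitted.

\bigskip\noindent
{\bf C. A freeness theorem.}
Shafarevich conjectured that the absolute Galois group of $\QQ^{\rm ab}$ is a free profinite
group. The corresponding statement for $\Qb(x)$ is due to Douady \cite{Dou}, and for
$\overline{\FF}_p(x)$ to Harbater \cite{Ha3} and Pop \cite{Po1}. These last fields are the
residue fields of the ring $\Zb(x)$, obtained from $\Zb[x]$ by inverting the polynomials whose
coefficients generate the unit ideal. The group $\pi_1(\Spec\Zb(x))$ classifies the covers of
$\PP^1_{\Zb}$ whose branch locus contains no fiber. We prove that it is free as well, and we
do so for any arithmetic surface.

\begin{definition}\label{def.open}
An \emph{open curve} over $\cO_K$ is a smooth, quasi-projective, and surjective morphism
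$V\to\Spec\cO_K$ of relative dimension $1$, with geometrically irreducible generic fiber. We
let $R(V)\subset\Qb(V)$ be the ring of those functions which, for some finite extension $L/K$,
are regular on a fiberwise dense open subset of $V_{\cO_L}$. We set
$\Pi(V):=\pi_1(\Spec R(V))$.
\end{definition}

For instance, $R({\mathbb A}^1_{\ZZ})=\Zb(x)$, because $\Zb$ is a B\'ezout domain.

\medskip\noindent
{\bf Theorem \ref{free}.} {\em Let $V$ be an open curve over $\cO_K$.
\begin{enumerate}[\rm (1)]
\item The profinite group $\Pi(V)$ is free of countably infinite rank.
\item Let $G\to H$ be any surjection of finite groups, with kernel $A$. Let $V_1\to V$ be an
$H$-torsor such that $V_1\to\Spec\cO_K$ has geometrically irreducible fibers. After enlarging
$K$ and replacing $V$ by a fiberwise dense open subset, there exists a $G$-torsor $W\to V$ such
that $W/A\simeq V_1$ as $H$-torsors, and such that $W\to\Spec\cO_K$ has geometrically
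irreducible fibers.
\end{enumerate}}
\medskip

This theorem has no bearing on Shafarevich's conjecture for $\QQ^{\rm ab}$ itself.

\bigskip\noindent
{\bf D. Method of proof.}

\begin{emp}\label{sum}
A cover with everywhere good reduction is an integral point of a parameter space. By Rumely's
Local-Global Principle, such a point exists once we find a geometrically irreducible family
of covers which has a good member in every characteristic. We find such a family in two steps.

When $G$ is cyclic of order $q=p^k$, the Kummer covers of a given type form a geometrically
irreducible family over $\QQ(\zeta_q)$. This field has only one prime above $p$, so that one
lifting from characteristic $p$ is all that is needed (\ref{cyclic}). For a general group, we
attach these cyclic covers to a trivial cover along pairwise disjoint sections, and we smooth
the resulting nodal curve over $\cO_K[[t]]$. The ring $\cO_K((t))$ has a residue field above
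every prime of $\cO_K$, and $K$ is algebraically closed in its field of fractions. Hence
the cover obtained by inverting $t$ is itself a family of the required kind
(\ref{specialize}).
\end{emp}

The idea of patching cyclic covers over a power series ring and then specializing is
Harbater's \cite{Ha1}. Its use for split embedding problems, and the deduction of freeness
from projectivity, follow \cite{Ha3}, \cite{Po1}, and \cite{Po2}. Sections \ref{sec.points}
and \ref{sec.cyclic} prepare the construction, which is carried out in section
\ref{sec.patch}. The three theorems are deduced from it in sections \ref{sec.good} and
\ref{sec.free}.

\tableofcontents

\section{Integral points and specialization}\label{sec.points}

We recall the Local-Global Principle and draw two consequences from it. The following
statement is due to Rumely \cite{Rum}; see \cite{MB1}, 1.7, or \cite{GLL}, 7.9.

\begin{theorem}\label{rumely}
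Let $W\to\Spec\cO_K$ be separated, surjective, and of finite type. If $W$ is irreducible and
$W_K$ is geometrically irreducible, then $W(\Zb)\ne\emptyset$.
\end{theorem}

We write $\cO_K((t)):=\cO_K[[t]][1/t]$.

\begin{lemma}\label{specialize}
Let $R$ be a finitely generated $\cO_K$-subalgebra of $\cO_K((t))$. Then there exist a finite
extension $L/K$ and a homomorphism of $\cO_K$-algebras $R\to\cO_L$.
\end{lemma}

\begin{proof}
The ring $R$ is a domain. For each prime ideal $\p$ of $\cO_K$, the homomorphism
$R\to k(\p)((t))$ gives a point of $\Spec R$ above $\p$. The ring $R\otimes_{\cO_K}\Qb$ is
contained in $K((t))\otimes_K\Qb=\bigcup_L L((t))$, and is thus a domain. So \ref{rumely}
applies to $\Spec R$.
\end{proof}

We say that a finite group acts \emph{freely} on a scheme when no element other than $1$ fixes
a geometric point.

\begin{lemma}\label{sections}
Let $U$ be an open curve over $\cO_K$ on which a finite group $H$ acts freely. Let
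$U^\circ\subseteq U$ be an open subset which surjects onto $\Spec\cO_K$, and let $m\ge0$. After
enlarging $K$, there exist $y_1,\dots,y_m\in U^\circ(\cO_K)$ such that the sections $hy_i$,
for $h\in H$ and $i\le m$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_{m-1}$ have been found. Removing their translates from $U^\circ$
deletes a closed subset which is finite in each fiber. What is left is an open curve, and
\ref{rumely} provides a section $y_m$ of it after enlarging $K$. The translates of $y_m$ are
pairwise disjoint because the action is free.
\end{proof}

\section{Cyclic covers of the projective line}\label{sec.cyclic}

The main result of this section is Proposition \ref{cyclic}. Its proof uses the Oort
Conjecture, now a theorem of Obus--Wewers \cite{OW} and Pop \cite{Po3}, in the following form.

\begin{theorem}\label{oort}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $C$ be a finite
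cyclic group. Every $C$-cover over $k$ is the special fiber of a $C$-cover over a discrete
valuation ring which is a finite extension of the ring of Witt vectors $W(k)$.
\end{theorem}

\begin{proposition}\label{cyclic}
Let $C$ be a cyclic group whose order $q>1$ is a power of a prime $p$, and let $g_0\ge2$. Then
there exist a number field $K$, a $C$-cover $f:D\to\PP^1_{\cO_K}$ with $D$ of genus at least
$g_0$, and a section $d\in D(\cO_K)$, such that:
\begin{enumerate}[\rm (a)]
\item $f(d)=\infty$;
\item for every geometric point $s$ of $\Spec\cO_K$, the identity is the only automorphism of
$D_s$ which fixes $d_s$.
\end{enumerate}
In particular, $f^{-1}(\infty)$ is the disjoint union of the sections $cd$, $c\in C$, and $f$
is a $C$-torsor over a neighborhood of $\infty$.
\end{proposition}

\begin{proof}
Fix a generator $\sigma$ of $C$ and a primitive $q$-th root of unity $\zeta$, and set
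$\cO:=\ZZ[\zeta]$. Let $n$ be prime to $p$. The Witt vector $(x^n,0,\dots,0)$ defines an
Artin--Schreier--Witt $C$-cover of the projective line over $\overline{\FF}_p$. It dominates
the curve $y^p-y=x^n$, so its genus $g$ is at least $g_0$ when $n$ is large. By \ref{oort}, it
lifts to a $C$-cover $D_0\to\PP^1_{R_0}$, with $R_0$ a finite extension of
$W(\overline{\FF}_p)$. We can assume that $\zeta\in R_0$ and, after a change of coordinate,
that $\infty$ is not a branch point of the generic fiber. By Kummer theory, the geometric
generic fiber of $D_0$ is the smooth model of a curve
\begin{equation}\label{kummer}
y^q=\prod_{i=1}^r(x-b_i)^{e_i},\qquad \sigma(x,y)=(x,\zeta y).
\end{equation}
Here the $b_i$ are distinct, $0<e_i<q$, $q$ divides $\sum e_i$, and some $e_i$ is prime to $p$.

Keep the exponents $e_i$ fixed, and let $T\subset{\mathbb A}^r_{\cO[1/p]}$ be the open subset
where the coordinates $b_1,\dots,b_r$ are pairwise distinct. The normalization of $\PP^1_T$ in
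the extension \eqref{kummer} is a $C$-cover over $T$, of genus $g$. Indeed, it is a $C$-torsor
away from the sections $x=b_i$. \'Etale locally along $x=b_i$, it is a disjoint union of copies
of $w^{n_i}=x-b_i$, with $n_i:=q/\gcd(q,e_i)$. So it is smooth over $T$, and its fibers are
geometrically connected because $n_i=q$ for some $i$.

Let $M$ be the $\cO$-scheme which classifies tricanonically embedded smooth curves
$D\subset\PP^{5g-6}$ of genus $g$, together with an automorphism $\sigma$ and a morphism
$f:D\to\PP^1$ of degree $q$, such that $f\sigma=f$, $\sigma^q=1$, and $\sigma^{q/p}\neq 1$ on
every fiber. It is separated and of finite type, by the theory of Hilbert schemes (see
\cite{DM}, \S1). Let $T'\to T$ be the ${\rm PGL}_{5g-5}$-torsor of tricanonical embeddings of
the above family, and let $W$ be the closure of the image of $T'\to M$. Then $W$ is irreducible
with geometrically irreducible generic fiber, since this is true of $T'$.

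The image of $W$ in $\Spec\cO$ contains $\Spec\cO[1/p]$. A tricanonical embedding of $D_0$
defines a morphism $\Spec R_0\to M$, which maps the generic point into the image of $T'$. It
therefore maps the closed point into $W$. As $\cO$ has a single prime above $p$, the morphism
$W\to\Spec\cO$ is surjective. Theorem \ref{rumely} now gives a $C$-cover
$f:D\to\PP^1_{\cO_K}$ of genus $g$.

The scheme $\Aut_{D/\cO_K}$ is finite and unramified over $\cO_K$ (\cite{DM}, 1.11). The
complement $N$ of its unit section is thus finite over $\cO_K$. The projection to $D$ of
$\{(a,z)\in N\times D\mid az=z\}$ is a closed subset $E$, finite in each fiber. After enlarging
$K$, the open curve $D\setminus E$ has a section $d$ (\ref{rumely}), and $d$ satisfies (b).
Finally, ${\rm SL}_2(\Zb)$ acts transitively on $\PP^1(\Zb)$ because $\Zb$ is a B\'ezout domain.
So (a) holds after enlarging $K$ and changing the coordinate.
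\end{proof}

\section{Patching over a ring of integers}\label{sec.patch}

We treat the smooth and the singular cases together, and first fix some notation.

\begin{emp}\label{data}
Let $G=A\rtimes H$ be a finite group, and denote by $\bar g$ the image in $H$ of $g\in G$. Let
$Y$ be a flat projective $\cO_K$-scheme with an action of $H$, such that $Y_K$ is a smooth
curve. Let $U^\circ\subseteq U$ be two open subsets of $Y$ which are open curves. We assume
that
\begin{enumerate}[\rm (i)]
\item $U$ is stable under $H$, and $H$ acts freely on $U$;
\item $U^\circ\to\Spec\cO_K$ has geometrically irreducible fibers.
\end{enumerate}
Let $R$ be an $\cO_K$-algebra. A \emph{solution over $R$} consists of a finite locally free
morphism $f:Z\to Y_R$ of degree $|A|$, an action of $G$ on $Z$ with $f\circ g=\bar g\circ f$
for all $g\in G$, and a closed subscheme $\Sigma\subseteq U_R$ finite over $R$, such that:
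\begin{enumerate}[\rm (1)]
\item $f$ is an $A$-torsor over $Y_R\setminus\Sigma$;
\item $f^{-1}(U_R)$ is smooth over $R$;
\item $f^{-1}(U^\circ_R)\to\Spec R$ has geometrically irreducible fibers.
\end{enumerate}
Any base change of a solution is a solution.
\end{emp}

\begin{theorem}\label{patch}
Keep the notation of {\rm \ref{data}}. After enlarging $K$, there exists a solution over
$\cO_K$.
\end{theorem}

We construct a solution over $\cO_K((t))$ in \ref{base}--\ref{generic}. The proof of
Theorem \ref{patch} is completed in \ref{endproof}.

\begin{emp}\label{base}
{\it The base.} Choose generators $a_1,\dots,a_m$ of $A$, each different from $1$ and of prime
power order. Repetitions are allowed. Let $C_i:=\langle a_i\rangle$. After enlarging $K$, we
have over $\cO:=\cO_K$ a $C_i$-cover $f_i:D_i\to\PP^1$ with a section $d_i$ as in \ref{cyclic},
and sections $y_i$ of $U^\circ$ as in \ref{sections}. Enlarging $K$ again, we can assume that
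the normal bundle of each $y_i$ is trivial, so that the completion of $Y$ along $y_i$ is
$\Spf\cO[[z_i]]$.

Set $\Lambda:=\cO[[t]]$ and $\Lambda':=\cO((t))$. Since $t$ lies in the Jacobson radical of
$\Lambda$, we have:
\begin{equation}\label{star}
\parbox{0.8\textwidth}{\it A closed subset of a proper $\Lambda$-scheme which does not meet
the locus $t=0$ is empty.}
\end{equation}

Let $\cY$ be the blowing-up of $Y_\Lambda$ along the disjoint union of the closed subschemes
$hy_i\cap\{t=0\}$. The group $H$ acts on $\cY$, and $\cY_{\Lambda'}=Y_{\Lambda'}$. Over a
neighborhood of a point of the center, $\cY$ is \'etale over the union of the two charts
$\Spec\Lambda[u]$ and $\Spec\Lambda[z,w]/(zw-t)$, where $z=tu$ and $w=1/u$. So $\cY$ is flat and
projective over $\Lambda$. Its fiber $\cY_0$ at $t=0$ is obtained from $Y$ by attaching a
projective line $hP_i$ to each section $hy_i$. We identify $P_i$ with $\PP^1_{\cO}$ by means of
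$u:=z_i/t$, so that $P_i$ is attached along $\infty$. The $t$-adic completion $\widehat{\cY}$ of
$\cY$ induces the formal scheme $\Spf\cO[u][[t]]$ on the open subset
$P_i^\circ:=P_i\setminus\{\infty\}$ of $\cY_0$.
\end{emp}

\begin{emp}\label{degenerate}
{\it The cover at $t=0$.} When a subgroup $J$ of $G$ acts on a scheme $X$, we denote by
$G\times^JX$ the induced $G$-scheme, and by $[g,x]=[gj,j^{-1}x]$ its points. Consider the
morphisms
$$G\times^HY\to Y,\quad [g,y]\mapsto\bar gy,\qquad\text{and}\qquad
G\times^{C_i}D_i\to\coprod_{h\in H}hP_i,\quad[g,z]\mapsto\bar gf_i(z).$$
The first one is the trivial $A$-torsor. Let $\Sigma_i\subset P_i^\circ$ be the branch locus of
$f_i$, which is finite over $\cO$. The second morphism is finite locally free, and is an
$A$-torsor outside the translates of $\Sigma_i$.

The preimage of $\bigcup_hhy_i$ under the first morphism is the disjoint union of the sections
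$[g,y_i]$, $g\in G$. The preimage of the sections at infinity under the second morphism is the
disjoint union of the sections $[g,d_i]$, $g\in G$. We glue $[g,y_i]$ to $[g,d_i]$, for all $g$
and $i$. This gives a $G$-scheme $\cZ_0$ with an equivariant finite locally free morphism
$\cZ_0\to\cY_0$, which is an $A$-torsor outside $\Sigma_0:=\bigcup_{h,i}h\Sigma_i$.
\end{emp}

\begin{emp}\label{deform}
{\it The deformation.} The formal scheme $\widehat{\cY}$ is covered by the two $H$-stable open
subsets
$${\mathfrak U}:=\widehat{\cY}\setminus\Sigma_0\qquad\text{and}\qquad
{\mathfrak V}:=\coprod_{h,i}hP_i^\circ=\coprod_iH\times\Spf\cO[u][[t]].$$
Over ${\mathfrak U}$, the morphism $\cZ_0\to\cY_0$ is finite \'etale. Hence it lifts uniquely,
together with the action of $G$. Over ${\mathfrak V}$, we lift it by the $t$-adic completion of
the constant family $\coprod_iG\times^{C_i}f_i^{-1}(P_i^\circ)_\Lambda$. On
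${\mathfrak U}\cap{\mathfrak V}$, the two liftings are finite \'etale with the same reduction.
There is thus a unique isomorphism between them which is the identity modulo $t$, and it is
equivariant by uniqueness. We obtain a locally free $\cO_{\widehat{\cY}}$-algebra of rank $|A|$
with an action of $G$. By Grothendieck's Existence Theorem (\cite{EGA}, III.5.1.4), it comes
from an equivariant finite morphism $\cZ\to\cY$, whose fiber at $t=0$ is $\cZ_0\to\cY_0$. By
\eqref{star}, this morphism is locally free of degree $|A|$. In particular, $\cZ$ is flat and
projective over $\Lambda$.
\end{emp}

\begin{lemma}\label{generic}
The morphism $\cZ_{\Lambda'}\to Y_{\Lambda'}$ is part of a solution over $\Lambda'$.
\end{lemma}

\begin{proof}
Let $\cS\subseteq\cY$ be the closed subset over which $A\times\cZ\to\cZ\times_{\cY}\cZ$ is not an
isomorphism. It is defined by a determinant, so $\cS\cap\cY_0=\Sigma_0$. Each of the following
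closed subsets misses the locus $t=0$, and is therefore empty by \eqref{star}:
\begin{itemize}
\item the set of points of $\cS$ which are not isolated in their fiber over $\Lambda$;
\item the intersection of $\cS$ with the preimage of $Y\setminus U$;
\item the set of points of $\cZ$ above $\cS$ at which $\cZ\to\Spec\Lambda$ is not smooth.
\end{itemize}
For the last set, we use that $\cZ$ is flat over $\Lambda$ and that the $D_i$ are smooth over
$\cO$. Thus $\Sigma:=\cS_{\Lambda'}$ is finite over $\Lambda'$ and contained in $U_{\Lambda'}$,
and Conditions (1) and (2) in \ref{data} hold.

Let us prove Condition (3). Let $\p$ be a prime ideal of $\cO$, possibly zero, and let $k$ be an
algebraic closure of $k(\p)$. Let $\Gamma$ be the normalization of the closure of $U^\circ_k$ in
$Y_k$. It is a smooth curve over $k$, and $\Gamma\to Y_k$ is an open immersion over $U_k$. Let
$\Gamma'$ be the blowing-up of $\Gamma_{k[[t]]}$ at those points of its closed fiber which lie
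over the sections $hy_i$. It maps to $\cY$, and we set $X:=\cZ\times_{\cY}\Gamma'$. Then $X$ is
flat and projective over $k[[t]]$, and its generic fiber is smooth by (1) and (2).

The closed fiber of $X$ is a reduced nodal curve. It consists of the curves $[a,\Gamma]$,
$a\in A$, and of copies of the $(D_i)_k$, each of which meets some $[a,\Gamma]$. Since $y_i$ is a
section of $U^\circ$, the copy $[a,(D_i)_k]$ is present for every $a\in A$ and every $i$. It meets
$[a,\Gamma]$ at $[a,d_i]$, and it meets $[aa_i,\Gamma]$ at $[a,a_id_i]=[aa_i,d_i]$. As the $a_i$
generate $A$, the closed fiber is connected. By semicontinuity of $h^0$, the generic fiber of
$X$ is geometrically connected and, being smooth, geometrically irreducible.

This proves (3) at the image of $\Spec k((t))\to\Spec\Lambda'$. When $\p\neq0$, we have
$\Lambda'/\p\Lambda'=k(\p)((t))$, so there is no other point above $\p$. When $\p=0$, we note
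that $\cZ$ is smooth and proper over the integral scheme $\Spec(\Lambda'\otimes_{\cO}K)$. One of
its fibers is geometrically connected, and hence all of them are.
\end{proof}

\begin{emp}\label{endproof}
{\it Proof of Theorem {\rm \ref{patch}}.} The ring $\Lambda'$ is the filtered union of its
finitely generated $\cO$-subalgebras. The solution found in \ref{generic} descends to a solution
over one such subalgebra $R$. For the data and for (1) and (2), this follows from \cite{EGA},
IV.8.8.2, 8.10.5, 11.2.6, and 17.7.8. For (3), it follows from \cite{EGA}, IV.9.7.7 and 8.3.4.
Lemma \ref{specialize} provides a homomorphism $R\to\cO_L$, and base change gives a solution
over $\cO_L$. \qed
\end{emp}

\section{Covers with everywhere good reduction}\label{sec.good}

We now apply the construction to smooth curves, and then discuss the hypotheses.

\begin{theorem}\label{split}
Let $G=A\rtimes H$ be a finite group, and let $Y\to B$ be an $H$-cover over $\cO_K$. After
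enlarging $K$, there exist a $G$-cover $Z\to B$ and a $B$-morphism $Z\to Y$ which is an
$A$-cover and is equivariant with respect to $G\to H$.
\end{theorem}

\begin{proof}
The fixed locus of an element $h\ne1$ of $H$ is closed in $Y$, and is finite in each fiber. Let
$U=U^\circ$ be the complement of the union of these loci. Let $f:Z\to Y$ and $\Sigma$ be a
solution given by \ref{patch}. The projective scheme $Z$ is smooth over $\cO_K$ above $U$, by
\ref{data} (2), and above $Y\setminus\Sigma$, by \ref{data} (1). Since $f$ is flat, $f^{-1}(U)$
is dense in each fiber of $Z$, so $Z$ is a smooth curve by \ref{data} (3). The composition
$Z\to B$ is finite locally free of degree $|G|$. The group $G$ acts freely on
$f^{-1}(U\setminus H\Sigma)$, and this open subset meets every fiber. Hence the action is
faithful on every fiber.
\end{proof}

\begin{theorem}\label{inverse}
Let $G$ be a non-trivial finite group. Then there exist a number field $K$ and a $G$-cover
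$Z\to\PP^1_{\cO_K}$. Moreover, $Z$ can be chosen so that $G$ is the full automorphism group of
every geometric fiber of $Z\to\Spec\cO_K$.
\end{theorem}

\begin{proof}
The first statement is the case $H=1$ and $Y=B=\PP^1$ of \ref{split}. For the second, we run the
construction of section \ref{sec.patch} with $A=G$ and $U^\circ=U=Y=\PP^1$. We take $m\ge3$, and
we choose the curves $D_i$ of pairwise distinct genera, as \ref{cyclic} allows.

Let $X$ be a geometric fiber of $\cZ_0\to\Spec\cO$. Its components are the lines
$\ell_g:=[g,\PP^1]$, $g\in G$, each of which carries $m$ nodes, and the curves $[g,D_i]$, which
have genus at least $2$. So $X$ is a stable curve. We claim that $\Aut(X)=G$. An automorphism
$\varphi$ of $X$ permutes the lines, and after composing it with an element of $G$ we can assume
that $\varphi(\ell_1)=\ell_1$. Suppose that $\varphi(\ell_g)=\ell_g$. The $m$ components which
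meet $\ell_g$ have distinct genera, so $\varphi$ preserves each $[g,D_i]$ and fixes each node
$[g,d_i]$. As $m\geq 3$, $\varphi$ is the identity on $\ell_g$. By \ref{cyclic} (b), it is the
identity on each $[g,D_i]$, and therefore it preserves $\ell_{ga_i}$. Since the $a_i$ generate
$G$, we find that $\varphi$ is the identity, and the claim follows.

Stability is an open condition on the base, so $\cZ$ is a stable curve over $\Lambda$ by
\eqref{star}. The scheme $\Aut_{\cZ/\Lambda}$ is finite and unramified over $\Lambda$
(\cite{DM}, 1.11). The sections defined by the elements of $G$ are open and closed in it. By the
claim and \eqref{star}, they are pairwise disjoint and their complement is empty. Thus
$\Aut_{\cZ/\Lambda}$ is the constant group scheme $G$. In \ref{endproof}, we can take $R$ large
enough for this to hold over $R$ (\cite{EGA}, IV.8.10.5), and it then holds over $\cO_L$.
\end{proof}

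\begin{remark}\label{overZ}
By the theorem of Abrashkin and Fontaine \cite{Fon}, the only smooth curve over $\ZZ$ is
$\PP^1_\ZZ$ (see \cite{BMP}, section 2). If there exists a $G$-cover over $\ZZ$, then reduction
modulo $2$ embeds $G$ in ${\rm PGL}_2(\FF_2)=S_3$. So it is necessary to enlarge $K$ in Theorem
\ref{split}.
\end{remark}

\begin{example}\label{nonsplit}
Theorem \ref{split} does not extend to arbitrary surjections $G\to H$. Let $H:=S_3$ act on
$Y:=\PP^1_\ZZ$ through $\lambda\mapsto1/\lambda$ and $\lambda\mapsto1-\lambda$. The function
$(\lambda^2-\lambda+1)^3/(\lambda^2(\lambda-1)^2)$ defines an $H$-cover $Y\to\PP^1_\ZZ$. In
characteristic $3$, the point $\lambda=-1$ is fixed by all of $H$. Let $G$ be the non-abelian
group $\ZZ/3\ZZ\rtimes\ZZ/4\ZZ$. It has a unique element $\iota$ of order $2$, and
$G/\langle\iota\rangle\simeq H$. No proper subgroup of $G$ surjects onto $H$.

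Suppose that a $G$-cover $Z$ dominates $Y$ as in \ref{split}, over a strictly henselian discrete
valuation ring $R$ of characteristic $0$ and residue characteristic $3$. Let $z$ be a geometric
point of the closed fiber of $Z$ above $\lambda=-1$. Its stabilizer surjects onto $H$, and is
thus equal to $G$. The fixed scheme of $\iota$ is smooth over $R$ because $2$ is invertible, and
it is finite over $R$. So it is a disjoint union of sections, exactly one of which passes through
$z$. Since $\iota$ is central, this section is fixed by $G$. But the stabilizer of a point in a
finite group acting faithfully on a smooth curve in characteristic $0$ is cyclic, and we have a
contradiction.
\end{example}

\section{Freeness of the fundamental group}\label{sec.free}

The obstruction in Example \ref{nonsplit} sits at a closed point. We show in this section that no
obstruction remains when the covers are only considered over fiberwise dense open subsets.

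\begin{theorem}\label{free}
Let $V$ be an open curve over $\cO_K$.
\begin{enumerate}[\rm (1)]
\item The profinite group $\Pi(V)$ is free of countably infinite rank.
\item Let $G\to H$ be any surjection of finite groups, with kernel $A$. Let $V_1\to V$ be an
$H$-torsor such that $V_1\to\Spec\cO_K$ has geometrically irreducible fibers. After enlarging
$K$ and replacing $V$ by a fiberwise dense open subset, there exists a $G$-torsor $W\to V$ such
that $W/A\simeq V_1$ as $H$-torsors, and such that $W\to\Spec\cO_K$ has geometrically
irreducible fibers.
\end{enumerate}
\end{theorem}

The proof is given in \ref{proof.free}, once we know that $\Pi(V)$ is projective
(\ref{projective}). We will use the following special cases of two theorems of Gabber, Liu, and
Lorenzini.

\begin{facts}\label{GLL}
Let $X$ be a projective $\cO_K$-scheme with fibers of dimension $1$, and let $\cO_X(1)$ be very
ample.
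\begin{enumerate}[\rm (i)]
\item {\rm (\cite{GLL}, 3.3.)} Let $V'\subseteq X$ be open. For some $n>0$, there is a section of
$\cO_X(n)$ whose zero locus contains $X\setminus V'$, but contains no irreducible component of
positive dimension of a fiber of $V'$.
\item {\rm (\cite{GLL}, 8.1.)} There is a finite $\cO_K$-morphism $X\to\PP^1_{\cO_K}$.
\end{enumerate}
\end{facts}

\begin{emp}\label{RL}
Let $V$ be an open curve over $\cO_K$, with function field $F_K$. We use the letter $v$ for the
generic points of the closed fibers of $V$, and for the associated valuations of $F_K$. Set
$R_K:=\bigcap_v\cO_{V,v}$. A function belongs to $R_K$ exactly when it is regular on a fiberwise
dense open subset. Applying \ref{GLL} (i) to a projective closure of $V$, we see that every
fiberwise dense open subset contains an affine one. Thus $\Spec R_K$ is the inverse limit of the
fiberwise dense open subsets of $V$. Its points are the points $v$ and the generic point. A
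non-zero function vanishes at finitely many $v$ only, so $R_K$ is a Dedekind domain.

For a finite extension $L/K$, we define $F_L$ and $R_L$ in the same way, using $V_{\cO_L}$. Then
$R(V)=\bigcup_LR_L$ is a normal domain with field of fractions $\Qb(V)$. Every finite \'etale
cover of $\Spec R(V)$ comes from a finite \'etale cover of a fiberwise dense open subset of some
$V_{\cO_L}$. The former is connected if and only if the latter has geometrically irreducible
generic fiber.
\end{emp}

\begin{lemma}\label{range}
Let $a,b\in R_K$. Then there exists $c\in R_K$ such that $aR_K+bR_K=(a+bc)R_K$. In particular,
$R_K$ is a principal ideal domain, and $R_K^*\to(R_K/I)^*$ is surjective for every ideal $I$.
\end{lemma}

\begin{proof}
We can assume that $b\ne0$. Let $r:=-a/b$. We need $v(c-r)=\min(0,v(r))$ for all $v$. This means
that $c$ and $r$ have distinct images in $k(v)$ whenever $v(r)\ge0$.

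By \ref{GLL} (ii), there exists $x\in R_K$ whose image in each $k(v)$ is transcendental over the
prime field. Choose a non-zero polynomial $P\in\cO_K[T_1,T_2]$ with $P(x,r)=0$. When
$N>\deg_{T_1}P$, the polynomials $P(T,T^N)$ and $P$ have the same non-zero coefficients. Suppose
that $v(r)\ge 0$ and that $r=x^N$ in $k(v)$. Then $P(x,x^N)=0$ in $k(v)$, so $v$ lies above a
prime which divides all the coefficients of $P$. There are finitely many such $v$, and each of
them excludes at most one value of $N$. So we can take $c:=x^N$ for $N$ large.

The Dedekind domain $R_K$ is thus principal. If $I=bR_K$ and $a$ is invertible modulo $I$, then
$a+bc$ is a unit of $R_K$ congruent to $a$.
\end{proof}

\begin{lemma}\label{injective}
Let $\ell$ be a prime number, and assume that $K$ contains a primitive $\ell$-th root of unity.
Then $H^2_{\text{\rm \'et}}(\Spec R_K,\ZZ/\ell\ZZ)\to H^2(F_K,\ZZ/\ell\ZZ)$ is injective.
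\end{lemma}

\begin{proof}
All cohomology groups are \'etale, with coefficients in $\ZZ/\ell\ZZ$. In view of the
localization sequence
$$H^1(F_K)\longrightarrow\bigoplus_vH^2_v(\Spec R_K)\longrightarrow H^2(\Spec R_K)
\longrightarrow H^2(F_K),$$
we have to show that the first map is surjective. Let $\cO_v$ be the henselization of
$\cO_{V,v}$, and let $F_v:=\Frac(\cO_v)$. By excision, there is an exact sequence
$$H^1(\cO_v)\longrightarrow H^1(F_v)\longrightarrow H^2_v(\Spec R_K)\longrightarrow
H^2(\cO_v)\longrightarrow H^2(F_v).$$
Its last map is injective. Indeed, when $k(v)$ has characteristic $\ell$, we have
$H^2(\cO_v)=H^2(k(v))=0$. Otherwise, this map is the inclusion
${\rm Br}(\cO_v)[\ell]\subseteq{\rm Br}(F_v)[\ell]$. So $H^2_v(\Spec R_K)$ is a quotient of
$H^1(F_v)=F_v^*/F_v^{*\ell}$. When $v$ does not lie above $\ell$, the units of $\cO_v$ map to
zero in this quotient.

Let $S$ be a finite set of points $v$, containing those above $\ell$, and let $f_v\in F_v^*$ for
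$v\in S$. It suffices to find $f\in F_K^*$ which is a unit outside $S$ and satisfies
$f/f_v\in F_v^{*\ell}$ for all $v\in S$. By weak approximation and Hensel's Lemma, some
$f_0\in F_K^*$ satisfies the latter conditions. Since $R_K$ is principal, we can write
$f_0=f_1f_2$, where $f_1$ is a unit outside $S$ and $f_2$ is a unit at the points of $S$. By
\ref{range}, there exists $e\in R_K^*$ which is as close as we wish to $f_2$ at the points of $S$.
Then $e/f_2\in F_v^{*\ell}$ for $v\in S$, and we take $f:=f_1e$.
\end{proof}

\begin{proposition}\label{projective}
Let $V$ be an open curve over $\cO_K$. Then $\Pi(V)$ is a projective profinite group.
\end{proposition}

\begin{proof}
Let $\ell$ be a prime number. The group $H^2(\Pi(V),\ZZ/\ell\ZZ)$ embeds in
$H^2_{\text{\rm \'et}}(\Spec R(V),\ZZ/\ell\ZZ)$, by the Hochschild--Serre spectral sequence of the
universal cover. Passing to the limit over $L$ in \ref{injective}, we find that the latter group
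embeds in $H^2(\Qb(V),\ZZ/\ell\ZZ)$, which is zero by Tsen's Theorem.

An open subgroup $\Pi'$ of $\Pi(V)$ corresponds, after enlarging $K$ and shrinking $V$, to a
finite \'etale morphism $V'\to V$ of open curves (\ref{RL}). Since this morphism is finite, every
fiberwise dense open subset of $V'_{\cO_L}$ contains the preimage of a fiberwise dense open subset
of $V_{\cO_L}$. Hence $\Pi'=\Pi(V')$, and $H^2(\Pi',\ZZ/\ell\ZZ)=0$. It follows that
$H^2(P,\ZZ/\ell\ZZ)=0$ for every Sylow pro-$\ell$-subgroup $P$ of $\Pi(V)$. So $\Pi(V)$ has
cohomological dimension at most $1$, and is projective (\cite{Ser}, I.3.3, I.4.1, and I.5.9).
\end{proof}

\begin{emp}\label{proof.free}
{\it Proof of Theorem {\rm \ref{free}}.} Let $\varphi:\Pi(V)\to H$ and $\alpha:G\to H$ be
surjective, with $G$ finite, and let $A:=\ker\alpha$. For (2), we let $\varphi$ be the homomorphism
defined by $V_1$. By \ref{projective}, $\varphi$ lifts to a homomorphism $\Pi(V)\to G$. Its image
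$G_0$ satisfies $AG_0=G$. After enlarging $K$ and shrinking $V$, the lifting is given by a
$G_0$-torsor $U\to V$ such that $U$ is an open curve. In case (2), we can also assume that
$U/(A\cap G_0)\simeq V_1$.

Let $Y$ be the normalization of a projective closure of $V$ in the function field of $U$. Then
$Y$ is flat and projective over $\cO_K$, $G_0$ acts on it, $U$ is open in it, and $Y_K$ is a smooth
curve. All but finitely many fibers of $U$ are geometrically irreducible. Enlarge $K$ so that the
components of the remaining fibers are geometrically irreducible. Removing all components but one
from each of these fibers, we obtain an open subset $U^\circ$ as in \ref{data}.

Let $G':=A\rtimes G_0$, where $G_0$ acts on $A$ by conjugation, and let $\mu:G'\to G$ be the
surjective homomorphism $(a,g)\mapsto ag$. Theorem \ref{patch}, applied to $G'$, gives a solution
$(Z\to Y,\Sigma)$. Remove the image of $\Sigma$ from $V$, and its preimage from $U$ and $U^\circ$.
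Over the resulting fiberwise dense open subset, still denoted by $V$, the scheme $Z$ becomes a
$G'$-torsor $Z'$ with $Z'/A=U$. Then $W:=Z'/\ker\mu$ is a $G$-torsor over $V$, and
$W/A=U/(A\cap G_0)$.

Let $s$ be a geometric point of $\Spec\cO_K$, and let $G_s\subseteq G_0$ be the stabilizer of the
component $U^\circ_s$ of $U_s$. By \ref{data} (3), the preimage of $U^\circ_s$ is a connected
component of $Z'_s$, and it is stable under $A\rtimes G_s$. Hence $W_s$ has a connected component
which is stable under $AG_s$. In case (2), $V_s$ and $(V_1)_s$ are connected, so $\alpha(G_s)=H$
and $AG_s=G$. Thus the smooth scheme $W_s$ is connected for every $s$, and (2) is proved.

In general, we have $G_s=G_0$ when $s$ lies above the generic point, and then $W_s$ is again
connected. So $W$ defines a surjection $\psi:\Pi(V)\to G$ with $\alpha\circ\psi=\varphi$. Every
finite embedding problem for $\Pi(V)$ therefore has a surjective solution. As the field $\Qb(V)$ is
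countable, $\Pi(V)$ has countably many open subgroups. By Iwasawa's theorem (\cite{FJ}, \S 24.8), a
profinite group with these two properties is free of countably infinite rank. This proves (1).
\qed
\end{emp}

\end{document}
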